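\documentclass[a4paper,UKenglish,cleveref]{lipics-v2021}
\usepackage{amsmath,amssymb}
\hideLIPIcs
\nolinenumbers

\newcommand{\XX}{\mathfrak{X}}
\renewcommand{\AA}{\mathfrak{A}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Ck}[1]{\mathcal{C}^{#1}}
\newcommand{\cl}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\title{Identifying All Graphs via Boundedly Many Colours}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Finite Model Theory}
\keywords{counting logic, monadic second-order logic, homomorphism indistinguishability}

\begin{document}
\maketitle

\begin{abstract}
Cai, Fürer, and Immerman (1992) proved that counting logic cannot identify all graphs with a fixed number of variables. We show that this obstacle disappears once every vertex carries a constant number of bits: every graph has a vertex colouring with at most $2^{72}$ colours such that the coloured graph is identified in three-variable counting logic. The colouring is computable in polynomial time, and three variables are optimal.
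It follows that monadic second-order logic identifies every graph with a fixed number of variables. This settles, for all large $k$, the question of Lichter, Pago, and Seppelt (2023) whether $k$-variable counting monadic second-order logic is characterised by homomorphism counts or by a comonad. It also follows that, on graphs, the linear order in the Immerman--Vardi theorem can be traded for counting and $72$ unary predicates.
Finally, for logics closed under interpretations, we show that a collapse to isomorphism is the only way in which homomorphism counts can reach beyond counting logic.
\end{abstract}

\section{Introduction}

Bounding the number of variables of a logic yields a sequence of equivalence relations on graphs that approaches isomorphism. The first question about such a sequence is whether it gets there after finitely many steps. Consider first-order logic with counting, whose $k$-variable fragment $\Ck{k}$ corresponds to the $(k-1)$-dimensional Weisfeiler--Leman algorithm. Here the Cai--Fürer--Immerman (CFI) construction gives a negative answer: some $n$-vertex graphs can only be identified with $\Omega(n)$ variables~\cite{CFI}. The answer is also negative for linear-algebraic logic~\cite{Lichter,DGL} and for the cohomological Weisfeiler--Leman algorithm~\cite{Gkantzounis}.

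Some of these equivalences can be described by counting homomorphisms, or by isomorphisms in the co-Kleisli category of a comonad. Counting logic has both descriptions~\cite{Dvorak,ADW}, whereas Lichter, Pago, and Seppelt~\cite{LPS} proved that linear-algebraic logic is captured neither by homomorphism counts nor by a finite-rank comonad. They asked which logics are, and singled out the bounded-variable fragments of counting monadic second-order logic (CMSO). Their method would apply to CMSO given a suitable CFI-like construction.

We show that no such construction exists. The reason is a property of counting logic itself.

\begin{theorem}\label{thm:main}
Every graph $G$ has a vertex colouring $\chi$ with at most $2^{72}$ colours such that $(G,\chi)$ is identified by a $\Ck{3}$-sentence. Such a colouring can be computed in polynomial time.
\end{theorem}

The theorem holds for all structures whose relations have arity at most two. With $\lceil\log n\rceil$ bits per vertex it is trivial. To our knowledge, no bound independent of $n$ was known, even with any other constant in place of three. We have not optimised the number of colours. However, two variables do not suffice, and linearly many vertices may have to be marked (\cref{rem:optimal}). Note that boundedly many colours cannot make every graph rigid, as large disjoint unions show. Our colouring instead ensures that the remaining structure is that of a rooted forest.

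Since a colouring can be guessed by set quantifiers, we obtain the following answer to the question from~\cite{LPS}. Both element and set variables are counted.

\begin{theorem}\label{thm:mso}
Every graph is identified by a sentence of monadic second-order logic with $77$ variables. Hence, for every $k\geq77$, equivalence in $k$-variable CMSO is isomorphism. In particular, it is a homomorphism indistinguishability relation and is captured by a finite-rank comonad.
\end{theorem}

\Cref{thm:main} also bears on the search for a logic for \textsc{Ptime}. Fixed-point logic captures \textsc{Ptime} in the presence of a linear order~\cite{Immerman,Vardi}. Without an order, fixed-point logic with counting (FPC) does not~\cite{CFI}, and neither do rank logic~\cite{Lichter} or, according to a recent preprint, Choiceless Polynomial Time~\cite{OpenAI}. We show that far less than an order is missing.

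\begin{theorem}\label{thm:ptime}
There is an FPC-definable class $\mathcal K$ of graphs with $72$ unary predicates such that FPC captures \textsc{Ptime} on $\mathcal K$ and every graph can be expanded, in polynomial time, to a member of $\mathcal K$.
In particular, every polynomial-time property of graphs is defined by a sentence $\exists X_1\dots\exists X_{72}\,\phi$ and by a sentence $\forall X_1\dots\forall X_{72}\,\phi'$, where the $X_i$ are set variables and $\phi,\phi'$ are in FPC.
\end{theorem}

The proof of \cref{thm:main} fixes the colouring gradually. Colours are integer vectors, and at any time we are committed only to their \emph{sums} over the vertex classes of the current Weisfeiler--Leman colouring. We show that either the structure falls into independent parts, or some class has a block system whose blocks can all be told apart by well-chosen sums. In the second case the blocks become unions of classes. Our commitments are then again sums over classes, so the same colours can be used again, arbitrarily often.

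The nearest earlier results that we know of are of three kinds. Permutation groups without large alternating constituents admit colourings with boundedly many colours that only the identity preserves~\cite{Seress,Dolfi}. From this literature we borrow the idea of letting the colouring inside a block serve as the colour of that block. Automorphisms are of no use to us, however, because rigid graphs can be hard for counting logic. One of our cases rests instead on a combinatorial theorem of Babai~\cite{Babai}. Secondly, Corneil and Goldberg~\cite{CG} combined individualisation with a decomposition into independent parts to canonise graphs in time $2^{O(n)}$. Their choices form a \emph{sequence} of vertices, whose order a bounded colouring does not record. Thirdly, the analogue of \cref{thm:main} for sets of \emph{edges} is easy: one marks a rooted depth-first search forest, a standard device in monadic second-order logic, cf.~\cite{BC}. In dense graphs this cannot be simulated by vertex sets.

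Finally, we return to the general question of~\cite{LPS}. \Cref{thm:mso} gives a logic that is stronger than counting logic and is described by homomorphism counts because it collapses to isomorphism. A short independent argument shows that, for logics closed under first-order interpretations, this is the only possibility (\cref{thm:dichotomy}).

\section{Preliminaries}

Structures are finite and non-empty, and their relations have arity at most two. Graphs are simple. A colouring of the points of a structure is regarded as a family of unary relations. A sentence \emph{identifies} a structure if its finite models are precisely the isomorphic copies of that structure.

\subparagraph*{Coherent configurations.}
A \emph{coherent configuration} $\XX=(V,\tau)$ assigns a \emph{type} $\tau(x,y)$ to every pair in $V\times V$ such that
\begin{enumerate}
\item $\tau(x,x)\neq\tau(y,z)$ whenever $y\neq z$,
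\item $\tau(x,y)$ determines $\tau(y,x)$, and
\item for all types $a,b$, the number of $z$ with $\tau(x,z)=a$ and $\tau(z,y)=b$ depends only on $\tau(x,y)$.
\end{enumerate}
The \emph{parameters} of $\XX$ are these numbers, the transposition map on types, and the set of diagonal types. The \emph{fibres} are the classes of points with the same type $\tau(x,x)$. We regard $\XX$ as a structure with one relation for each type, and call a relation \emph{definable} if it is a union of these relations.

We use the following standard facts without further mention, see~\cite{CP,Otto}. A $\Ck{3}$-formula over definable relations with at most two free variables yields a definable relation. Thus definable sets are unions of fibres, and definable relations between two fibres are biregular. If $W$ is a class of a definable equivalence relation on $V$, then restricting $\tau$ to $W$ gives a coherent configuration $\XX[W]$. Its fibres are the non-empty intersections of $W$ with the fibres of $\XX$, and its parameters are inherited from $\XX$.

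\subparagraph*{Counting logic.}
Assigning to every pair of points of a structure $\AA$ its $\Ck{3}$-type yields a coherent configuration $\cl{\AA}$, the \emph{closure} of $\AA$. It is computed in polynomial time by the two-dimensional Weisfeiler--Leman algorithm, and its definable relations are the $\Ck{3}$-definable relations of $\AA$. The \emph{invariant} of $\AA$ lists the types in a canonical order, together with their atomic information and the parameters of $\cl{\AA}$. The invariant can be defined in FPC as an ordered structure. For every $\AA$, a single $\Ck{3}$-sentence expresses that a structure has the same invariant as $\AA$~\cite{Otto}.

\subparagraph*{Quotients.}
A \emph{quotient} of a fibre $C$ is the set $Q$ of classes of a definable equivalence relation on $C$. It is \emph{non-trivial} if $|Q|\geq2$. We regard a fibre as a quotient of itself. A relation between two quotients is definable if the corresponding relation between points is.

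For classes $X,Y$ of two quotients, let $\tau(X,Y)=\{\tau(x,y)\mid x\in X,\ y\in Y\}$. This set is determined by any one of its elements, and we call it the type of $(X,Y)$. All classes of a quotient have the same size, so counting classes amounts to counting points. Hence the facts above also apply to classes, and $(Q,\tau)$ is a coherent configuration with one fibre.

We say that $Y$ \emph{separates} $X$ and $X'$ if $\tau(X,Y)\neq\tau(X',Y)$. The number of classes of a given quotient that separate $X$ and $X'$ depends only on $\tau(X,X')$.

\begin{theorem}[Babai~\cite{Babai}]\label{thm:babai}
Consider a coherent configuration on $m$ points with one fibre and at least three types, whose only definable equivalence relations are equality and the full relation. Then any two distinct points are separated by at least $(\sqrt m-1)/2$ points.
\end{theorem}

\subparagraph*{Homomorphism indistinguishability.}
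For a graph class $\mathcal F$, write $G\equiv_{\mathcal F}H$ if $\hom(F,G)=\hom(F,H)$ for all $F\in\mathcal F$. Relations of this form are \emph{homomorphism indistinguishability relations}. The class of all graphs yields isomorphism~\cite{Lovasz}, and the class of graphs of treewidth less than $k$ yields $\Ck{k}$-equivalence for $k\geq2$~\cite{Dvorak}. A comonad on graphs \emph{captures} the isomorphism relation of its co-Kleisli category. Every relation captured by a finite-rank comonad is a homomorphism indistinguishability relation~\cite{DJR,Reggio}.

\section{Forestal Configurations}

In this section we describe the configurations that our colourings produce. They are essentially the forestal algebras of Evdokimov, Ponomarenko, and Tinhofer~\cite{EPT}. We include proofs of the properties that we need.

\begin{definition}
A \emph{split} of a coherent configuration $\XX=(V,\tau)$ is a definable equivalence relation $e\neq V\times V$ on $V$ such that, for $(x,y)\notin e$, the type $\tau(x,y)$ depends only on the fibres of $x$ and $y$. The classes of $e$ are its \emph{parts}. The configuration is \emph{forestal} if $|V|=1$ or if it has a split such that $\XX[W]$ is forestal for every part $W$.
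\end{definition}

\begin{lemma}\label{lem:hereditary}
If $\XX$ is forestal and $W$ is a class of a definable equivalence relation on its points, then $\XX[W]$ is forestal.
\end{lemma}
\begin{proof}
We use induction on the number of points. Let $e$ be a split with forestal parts. By induction, $\XX[W\cap W']$ is forestal for every part $W'$ that meets $W$. If there is only one such part, we are done. Otherwise, $e$ restricts to a split of $\XX[W]$ with parts $W\cap W'$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $e$ be a split of $\XX$ and let $\chi$ be a colouring of its points. If $\cl{\XX[W],\chi}$ is forestal for every part $W$, then $\cl{\XX,\chi}$ is forestal.
\end{lemma}
\begin{proof}
For $x,y$ in the same part $W$, let $\rho(x,y)$ be their $\Ck{3}$-type in $(\XX[W],\chi)$. For $x,y$ in different parts, let $\rho(x,y)$ be the pair $(\rho(x,x),\rho(y,y))$. Note that $\rho(x,x)$ determines how many points of each type lie in the part of $x$.

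We check that $\rho$ is coherent by counting the points $z$ with prescribed $\rho(x,z)$ and $\rho(z,y)$. If $x$ and $y$ lie in the same part, the count inside this part is determined by $\rho(x,y)$. If they lie in different parts, the counts inside these parts are determined by $\rho(x,x)$ and $\rho(y,y)$. In both cases, the remaining points $z$ are constrained only through $\rho(z,z)$. Their number is the total number of points of that type, less those in the parts of $x$ and $y$.

Because $e$ is a split, $\rho$ determines $\tau$ and $\chi$. Conversely, every class of $\rho$ is $\Ck{3}$-definable in $(\XX,\chi)$: relativise each quantifier to the $e$-class of one of the other variables. So $\rho$ is the closure of $(\XX,\chi)$, up to renaming types. By construction, $e$ is a split of $\rho$ and its parts are forestal.
\end{proof}

\begin{lemma}\label{lem:reconstruct}
Given only the parameters of a coherent configuration $\XX$, one can decide whether $\XX$ is forestal and, if so, construct an isomorphic copy of $\XX$. The time needed is polynomial in the number of points.
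\end{lemma}
\begin{proof}
Definable relations are represented as sets of types. Their Boolean combinations, transposes, compositions, and degrees can be computed from the parameters. We first explain how to find a split if there is one.

Join two distinct fibres if more than one type occurs between them. If the resulting graph is disconnected, then its components yield a split. So suppose that it is connected, and let $e$ be any split. If $C$ and $C'$ are joined, then $e$ meets $C\times C'$, so every part that meets $C$ also meets $C'$. Hence every part meets every fibre. Consequently, for all fibres $C,C'$, the set $(C\times C')\setminus e$ is a single type class that contains at least half of $C\times C'$.

Fix $C$. There is then at most one candidate for $e\cap(C\times C)$, and we check that it defines a non-trivial quotient $Q$. For every other fibre $C'$ there are at most two candidates for $e\cap(C\times C')$. A choice of candidates comes from a split precisely if each of them defines a map $C'\to Q$ and, between any two fibres, all pairs with different images in $Q$ have the same type. These conditions form a 2-SAT instance.

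If $\XX$ has more than one point and no split, we reject. Given a split, we compute the parameters of its parts and the number of parts of each kind. We treat the parts recursively and insert the types between different parts, which depend only on fibres. By \cref{lem:hereditary}, the choice of the split does not matter. The recursion tree has at most as many leaves as $\XX$ has points, and every inner node has at least two children.
\end{proof}

Since the copy is computed from the parameters alone, we obtain the following.

\begin{corollary}\label{cor:identified}
If $\cl{\AA}$ is forestal, then $\AA$ is identified by a $\Ck{3}$-sentence.
\end{corollary}

\section{Colourings with Forestal Closure}

In this section we prove \cref{thm:main}. Our colours are the vectors in $\{-30,\dots,30\}^{12}$, of which there are $61^{12}<2^{72}$. For a colouring $\chi$ and a set $X$ of points, write $\chi(X)=\sum_{x\in X}\chi(x)$. A vector in $\bbZ^{12}$ is \emph{admissible for $X$} if all its entries have absolute value at most $30\sqrt{|X|}$. The vectors admissible for a single point are exactly the colours.

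\begin{lemma}\label{lem:divide}
Let $X$ be partitioned into non-empty sets $X_1,\dots,X_r$. Every vector admissible for $X$ can be written as $b_1+\dots+b_r$ with $b_i$ admissible for $X_i$.
\end{lemma}
\begin{proof}
It suffices to consider $r=2$ and a single coordinate. For $p,q\geq1$ we have $\sqrt p+\sqrt q-\sqrt{p+q}\geq2-\sqrt2$, and therefore $\lfloor30\sqrt p\rfloor+\lfloor30\sqrt q\rfloor\geq30\sqrt{p+q}$.
\end{proof}

The next definition describes one step of the construction. We view a function $\sigma$ on a quotient as a colouring of the underlying points, in which every point receives the value of its class.

\begin{definition}
A non-trivial quotient $Q$ of a fibre $C$ of $\XX$ is \emph{resolvable} if, for every vector $b$ admissible for $C$, there is a function $\sigma\colon Q\to\bbZ^{12}$ such that
\begin{enumerate}
\item $\sigma(X)$ is admissible for $X$ for every $X\in Q$,
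\item $\sum_{X\in Q}\sigma(X)=b$, and
\item every $X\in Q$ is a union of fibres of $\cl{\XX,\sigma}$.
\end{enumerate}
\end{definition}

We postpone the proof of the following lemma to the end of the section.

\begin{lemma}\label{lem:key}
Every coherent configuration with at least two points has a split or a resolvable quotient. One of them can be found in polynomial time, and so can a function $\sigma$ for any given $b$.
\end{lemma}

\begin{proposition}\label{prop:colouring}
Let $\XX$ be a coherent configuration, and let $\beta(C)$ be admissible for $C$ for every fibre $C$. Then one can compute in polynomial time a colouring $\chi$ such that $\chi(C)=\beta(C)$ for all fibres $C$ and $\cl{\XX,\chi}$ is forestal.
\end{proposition}
\begin{proof}
We use induction on the number of points and, for a fixed number of points, downward induction on the number of fibres. If there is only one point $x$, put $\chi(x)=\beta(\{x\})$. Otherwise, apply \cref{lem:key}.

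Suppose that $\XX$ has a split. By \cref{lem:divide}, divide every $\beta(C)$ among the non-empty intersections of $C$ with the parts. Colour each part by induction and apply \cref{lem:glue}.

Now suppose that $Q$ is a resolvable quotient of a fibre $C$. Choose $\sigma$ for $b=\beta(C)$ and let $\XX'=\cl{\XX,\sigma}$. Every class $X\in Q$, and every fibre $C'\neq C$ of $\XX$, is a union of fibres of $\XX'$. In particular, $\XX'$ has more fibres than $\XX$. Divide the vectors $\sigma(X)$ and $\beta(C')$ among these new fibres. Induction gives a colouring $\chi$ with the resulting sums such that $\cl{\XX',\chi}$ is forestal.

Then $\chi(X)=\sigma(X)$ for all $X\in Q$, and $\chi$ has the required sums on the fibres of $\XX$. The value $\chi(X)$ is determined by the number of points of each colour in $X$. Hence $\sigma$, and with it $\XX'$, is $\Ck{3}$-definable in $(\XX,\chi)$. It follows that $(\XX,\chi)$ and $(\XX',\chi)$ have the same closure up to renaming types.

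On $n$ points, there are fewer than $n$ splitting steps in total, and fewer than $n$ consecutive refining steps. So the running time is polynomial.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{prop:colouring} to $\XX=\cl{G}$ and $\beta=0$. Then $\cl{G,\chi}$ is forestal, and \cref{cor:identified} applies.
\end{proof}

We now prepare the proof of \cref{lem:key} with two criteria for resolvability. The first applies when the classes are large enough to receive pairwise different sums.

\begin{lemma}\label{lem:large}
A quotient with $m\geq2$ classes of size $s$ is resolvable if $m\leq5^{12}s^6$.
\end{lemma}
\begin{proof}
Write $b=b_1+\dots+b_m$, where every entry of every $b_i$ is obtained by rounding the corresponding entry of $b/m$ up or down. These entries have absolute value at most $30\sqrt{s/2}+1\leq23\sqrt s$.

Let $h=\lfloor3\sqrt s\rfloor$. Then $(2h+1)^{12}\geq(5\sqrt s)^{12}\geq m$. So there are distinct vectors $v_1,\dots,v_m\in\{-h,\dots,h\}^{12}$ with sum zero: take pairs $\pm v$, and add $0$ if $m$ is odd. Give the $i$-th class the value $b_i+2v_i$. These values are admissible and sum to $b$. They are pairwise different because corresponding entries of the $b_i$ differ by at most one.
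\end{proof}

The second criterion stores only twelve bits in each class and lets the configuration do the rest.

\begin{lemma}\label{lem:random}
Let $P$ and $R$ be quotients with $|P|\geq2$. Suppose that
\begin{enumerate}
\item any two distinct classes of $P$ are separated by more than $2|P|^{1/3}$ classes of $R$, and
\item any two distinct classes of $R$ are separated by some class of $P$.
\end{enumerate}
Then $R$ is resolvable.
\end{lemma}
\begin{proof}
Choose labels $\lambda(Y)\in\{0,1\}^{12}$ for $Y\in R$ independently and uniformly at random. For $X\in P$, a set $A$ of types, and a coordinate $j$, let
\[
N_{A,j}(X)=|\{Y\in R\mid \tau(X,Y)\in A\text{ and }\lambda_j(Y)=1\}|.
\]
Fix distinct $X,X'\in P$. There is a set $A$ such that, for at least half of the classes $Y$ separating $X$ and $X'$, exactly one of $\tau(X,Y)$ and $\tau(X',Y)$ lies in $A$. Indeed, a random set $A$ achieves this in expectation. Then $N_{A,j}(X)-N_{A,j}(X')$ is a signed sum of $t>|P|^{1/3}$ independent random bits. It vanishes with probability at most
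\[
\binom{t}{\lfloor t/2\rfloor}2^{-t}\leq t^{-1/2}<|P|^{-1/6}.
\]
So it vanishes for all twelve coordinates with probability less than $|P|^{-2}$. By the union bound, we can fix labels such that any two classes of $P$ differ in some $N_{A,j}$.

In the closure of $(\XX,\lambda)$, every class of $P$ is then a union of fibres. By the second assumption, so is every class of $R$.

It remains to encode the labels by admissible values with sum $b$. Let $R=\{Y_1,\dots,Y_r\}$, with classes of size $s$. The first assumption gives $r\geq3$. For each coordinate $j$, successively choose integers $t_i\equiv2\lambda_j(Y_i)\pmod4$ such that
\[
ib_j/r-4<t_1+\dots+t_i\leq ib_j/r .
\]
The total falls short of $b_j$ by at most three. Correct this by adding one to up to three of the $t_i$, and put $\sigma_j(Y_i)=t_i$. Then $|t_i|\leq30\sqrt{s/3}+5\leq30\sqrt s$, so the values are admissible. Moreover $\lambda_j(Y_i)=\lfloor t_i/2\rfloor\bmod2$, so $\sigma$ determines $\lambda$.
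\end{proof}

In both lemmas, $\sigma$ can be computed in polynomial time. In \cref{lem:random}, the sets $A$ and then the labels are found by the method of conditional expectations. The conditional probabilities needed for the labels are products of binomial probabilities.

\begin{proof}[Proof of \cref{lem:key}]
If all fibres are singletons, then equality is a split. Otherwise, let $Q$ be a non-trivial quotient with the least possible number $m$ of classes, taken over all fibres. By \cref{lem:large}, we may assume that
\begin{equation}\label{eq:small}
m>5^{12}s^6\quad\text{whenever a quotient has $m$ classes of size $s$.}
\end{equation}
In particular, $m^{1/6}>25$. For a fibre $C'$, a relation $T\subseteq Q\times C'$, and $y\in C'$, write $T(y)=\{i\in Q\mid(i,y)\in T\}$. If $T$ is definable, then $|T(y)|$ does not depend on $y$.

\subparagraph*{Case 1: At least three types occur in $Q\times Q$.}
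By the minimality of $m$, the configuration $(Q,\tau)$ has no definable equivalence relations other than equality and the full relation. By \cref{thm:babai}, any two classes of $Q$ are separated by at least $(\sqrt m-1)/2>2m^{1/3}$ classes of $Q$. So \cref{lem:random} applies with $P=R=Q$.

In the remaining cases, all pairs of distinct classes of $Q$ have the same type.

\subparagraph*{Case 2: There are a fibre $C'$ and a definable $T\subseteq Q\times C'$ with $2\leq|T(y)|\leq m-2$.}
Passing to the complement if necessary, assume that $k=|T(y)|\leq m/2$. Let $R$ be the quotient of $C'$ that identifies $y$ and $y'$ if $T(y)=T(y')$. The sets $T(y)$ cover $Q$, so $R$ is non-trivial and $|R|\geq m$.

The distinct sets $T(y)$ form a design: every element of $Q$ lies in the same number $r$ of them, and every pair of distinct elements lies in the same number $\mu\geq1$. Double counting gives
\[
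rm=|R|k\qquad\text{and}\qquad \mu(m-1)=r(k-1).
\]
Thus $r\geq k$ and $r\geq(m-1)/(k-1)$, whence $r^2\geq m$. Also $\mu\leq r/2$. So any two classes of $Q$ are separated by at least $2(r-\mu)\geq\sqrt m>2m^{1/3}$ classes of $R$. Distinct classes of $R$ are separated by a class of $Q$ by construction. Hence \cref{lem:random} applies with $P=Q$.

\subparagraph*{Case 3: There is no such relation.}
Then $|T(y)|\in\{0,1,m-1,m\}$ for every definable $T$. Let $U$ be the union of the fibres that admit a definable map to $Q$. It contains the fibre underlying $Q$. On each fibre in $U$ the map is surjective. It is also unique, since two different maps would differ everywhere on the fibre and yield $|T(y)|=2$. Let $\pi\colon U\to Q$ be the union of these maps. Put $Q_y=Q\setminus\{\pi(y)\}$ for $y\in U$, and $Q_y=Q$ otherwise. For every fibre $C'$ and every definable $T\subseteq Q\times C'$, we now have
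\begin{equation}\label{eq:all}
T(y)\cap Q_y=\emptyset\ \text{ for all }y\in C'\qquad\text{or}\qquad T(y)\supseteq Q_y\ \text{ for all }y\in C'.
\end{equation}

Consider the definable equivalence relation whose classes are the sets $\pi^{-1}(i)$ and, if it is non-empty, the complement of $U$. If it is a split, we are done. Otherwise, call a pair $(x,y)$ with $x\in U$ \emph{far} if $\pi(x)\in Q_y$. There are fibres $C\subseteq U$ and $C'$ such that two different types $a,a'$ occur among the far pairs in $C\times C'$.

We call the sets $C_i=C\cap\pi^{-1}(i)$ \emph{blocks}. They form a quotient with $m$ classes, so their size $s$ satisfies \eqref{eq:small}. By \eqref{eq:all}, for all $y\in C'$ and $i\in Q_y$, both $a$ and $a'$ occur between $C_i$ and $y$. Define two quotients as follows.
\begin{itemize}
\item The quotient $P$ of $C$ identifies $x$ and $x'$ if $\pi(x)=\pi(x')$ and $\tau(x,y)=\tau(x',y)$ for all $y\in C'$ such that $(x,y)$ is far.
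\item The quotient $R$ of $C'$ identifies $y$ and $y'$ if $Q_y=Q_{y'}$ and $\tau(x,y)=\tau(x,y')$ for all $x\in C$ such that $(x,y)$ is far.
\end{itemize}
Every block consists of the same number $u$ of classes of $P$, and $2\leq u\leq s$. For $X\in P$ and $Y\in R$, either no pair in $X\times Y$ is far, or all are far and have the same type. It follows that distinct classes of $R$ are separated by a class of $P$.

The quotient $R$ is non-trivial. Otherwise, $Q_y$ would be constant, so $C'\not\subseteq U$ and $\tau(x,y)$ would not depend on $y\in C'$. Then some but not all points of $C$ would have a neighbour of type $a$, which is impossible. Hence $|R|\geq m$.

For $X,X'\in P$, let $D(X,X')$ be the number of classes of $R$ that separate them. This is a Hamming distance, so it satisfies the triangle inequality. Put $t=(m-1)/s^2$.

\begin{claim}\label{cl:same}
If $X\neq X'$ lie in the same block, then $D(X,X')\geq t$.
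\end{claim}
\begin{claimproof}
Let $g=\tau(X,X')$. Every pair of classes of type $g$ lies within a block, so there are at most $ms^2$ such pairs. Each of them is separated by exactly $D(X,X')$ classes of $R$.

Let $T$ consist of all $(i,y)\in Q\times C'$ such that $i\in Q_y$ and the class of $y$ separates some pair of type $g$ in the block $C_i$. This relation is definable, and it is non-empty because $X\neq X'$. By \eqref{eq:all}, every class of $R$ separates at least $m-1$ pairs of type $g$. Hence $D(X,X')\cdot ms^2\geq|R|(m-1)\geq m(m-1)$.
\end{claimproof}

\begin{claim}\label{cl:different}
For all distinct $X,X'\in P$, we have $D(X,X')\geq t/3$.
\end{claim}
\begin{claimproof}
Write $X\sim X'$ if $D(X,X')<t/3$. This relation is definable, reflexive, and symmetric. Suppose that it relates two distinct classes. By \cref{cl:same}, they lie in different blocks. Apply \eqref{eq:all}, for the fibre $C$, to the relation that contains $(i,x)$ if the class of $x$ has a $\sim$-neighbour in $C_i$. It shows that every class of $P$ has a $\sim$-neighbour in every block. This neighbour is unique by \cref{cl:same} and the triangle inequality.

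The relation is also transitive. Let $X\sim X'\sim X''$, and let $Z$ be the neighbour of $X$ in the block of $X''$. Then $D(Z,X'')<t$, so $Z=X''$ and $X\sim X''$.

Thus $\sim$ is a definable equivalence relation, each of whose classes contains exactly one element of $P$ from every block. It yields a quotient of $C$ with $u$ classes. As $2\leq u\leq s<m$, this contradicts the choice of $Q$.
\end{claimproof}

We have $|P|\leq ms$, and \eqref{eq:small} gives $t/3\geq m/(4s^2)>2(ms)^{1/3}$. So $R$ is resolvable by \cref{lem:random}.

\subparagraph*{Running time.}
An algorithm need not find a minimal quotient. It starts with any fibre of size at least two as $Q$. The minimality of $m$ was used only for the equivalence relations on $Q$, where it suffices to test those generated by a single type, for the two quotients called $R$, and for $\sim$. All of these are computable in polynomial time. If one of them gives a non-trivial quotient with fewer than $m$ classes, we restart with that quotient. Assumption~\eqref{eq:small} was used only for $Q$ and for the blocks of $C$, and if it fails for either, \cref{lem:large} applies. Finally, if a relation as in Case~2 exists, then there is one that consists of at most two types.
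\end{proof}

\begin{remark}\label{rem:optimal}
\Cref{thm:main} fails for $\Ck{2}$ with any fixed number $c$ of colours. In a disjoint union of $c^3+1$ triangles, two triangles are coloured alike. Replacing them by a hexagon that repeats their colour pattern twice gives a $\Ck{2}$-equivalent coloured graph.

Furthermore, suppose that $(G,\chi)$ is identified in $\Ck{3}$ and that all but $t$ vertices have the same colour. Naming these $t$ vertices by variables identifies $G$ in $\Ck{t+3}$. For the graphs of~\cite{CFI}, this forces $t=\Omega(n)$.
\end{remark}

\section{Monadic Second-Order Logic and Polynomial Time}

From now on, we encode the colours in binary by unary predicates $X_1,\dots,X_{72}$. This does not affect the closure.

\begin{proof}[Proof of \cref{thm:mso}]
Let the $\Ck{3}$-sentence $\phi$ identify the expansion of $G$ given by \cref{thm:main}. Then $\exists X_1\dots\exists X_{72}\,\phi$ identifies $G$. We eliminate the counting quantifiers with two further set variables $Y$ and $Z$. Let $\theta_0$ be true, and let
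\[
\theta_{t+1}(Y)=\exists Z\,(Z\subsetneq Y\wedge\theta_t(Z)),
\]
where $\theta_t(Z)$ is $\theta_t(Y)$ with the two set variables exchanged. Then $\theta_t(Y)$ expresses $|Y|\geq t$. Working from the inside out, replace every subformula $\exists^{\geq t}x\,\psi$ by $\exists Y\,(\theta_t(Y)\wedge\forall x\,(Y(x)\to\psi))$. The result has three element variables and $74$ set variables.

Isomorphism is homomorphism indistinguishability over all graphs, and it is captured by the identity comonad.
\end{proof}

\begin{proof}[Proof of \cref{thm:ptime}]
Let $\mathcal K$ be the class of graphs with $72$ unary predicates whose closure is forestal. By \cref{prop:colouring}, every graph can be expanded to a member of $\mathcal K$ in polynomial time.

FPC defines the invariant of a structure as an ordered structure. By the Immerman--Vardi theorem~\cite{Immerman,Vardi}, it can express every polynomial-time computation on this invariant. By \cref{lem:reconstruct}, such a computation decides membership in $\mathcal K$. For members, it also produces an isomorphic copy, to which any polynomial-time algorithm can be applied. Hence $\mathcal K$ is defined by an FPC-sentence $\gamma$, and FPC captures \textsc{Ptime} on $\mathcal K$.

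Given a polynomial-time property of graphs, let $\psi$ express on $\mathcal K$ that the underlying graph has this property. Take $\phi=\gamma\wedge\psi$ and $\phi'=\gamma\to\psi$.
\end{proof}

\section{Logics Closed Under Interpretations}

We finally explain why homomorphism counts cannot describe a logic like linear-algebraic logic, which lies strictly between counting logic and isomorphism.

Let $\equiv_1,\equiv_2,\dots$ be equivalence relations on graphs, each implied by isomorphism and preserved under taking complements. We call the sequence \emph{closed under interpretations} if, for every first-order interpretation $I$ of graphs in graphs and every $k$, there is a $k'$ such that $G\equiv_{k'}H$ implies $I(G)\equiv_kI(H)$. As usual, interpretations may have any dimension and may use finitely many copies of their domain. The bounded-variable fragments of Lindström extensions that allow interpretations of all dimensions give such sequences.

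\begin{theorem}\label{thm:dichotomy}
Let $\equiv_1,\equiv_2,\dots$ be closed under interpretations, and suppose that none of these relations is isomorphism. If $\equiv_k$ is a homomorphism indistinguishability relation, or is captured by a finite-rank comonad, then it is implied by $\Ck{\ell}$-equivalence for some $\ell$.
\end{theorem}
\begin{proof}
The first step is the one used in~\cite{LPS}. Seppelt~\cite{Seppelt} proved that a homomorphism indistinguishability relation preserved under complements equals $\equiv_{\mathcal F}$ for some minor-closed class $\mathcal F$. Apply this to $\equiv_k$. If $\mathcal F$ has bounded treewidth, we are done by~\cite{Dvorak}. Otherwise, $\mathcal F$ contains all planar graphs~\cite{RS}. We construct an interpretation $I$ such that $I(G)\equiv_{\mathcal F}I(H)$ implies $G\cong H$. Then some $\equiv_{k'}$ is isomorphism, a contradiction.

Let $G=(V,E)$ have $n$ vertices. The graph $I(G)$ contains the set $V^2$ and three copies $V_0,V_1,V_2$ of $V$. The copy $V_0$ induces $G$, and each of its vertices is adjacent to its copies in $V_1$ and $V_2$. A pair $(u,v)$ is adjacent to $u\in V_1$ and to $v\in V_2$. Finally, every vertex of $V_j$ receives $2(j+1)n$ pendant neighbours. The order of $I(G)$ determines $n$. Given $n$, the degree of a vertex determines its \emph{sort}, that is, whether it is pendant or lies in $V^2$, $V_0$, $V_1$, or $V_2$.

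Suppose that $I(G)\equiv_{\mathcal F}I(H)$, and let $K$ be planar. Attaching $a(v)$ leaves to each vertex $v$ of $K$ preserves planarity. The resulting homomorphism count is $\sum_h\prod_v\deg(h(v))^{a(v)}$, where $h$ ranges over the homomorphisms from $K$. By polynomial interpolation, $I(G)$ and $I(H)$ therefore admit equally many homomorphisms from $K$ in which every vertex is mapped to a prescribed sort.

Now draw an arbitrary graph $F$ in the plane so that only two edges meet in each crossing. Subdivide every edge such that its first segment has no crossing and every further segment has exactly one. Give all vertices the sort $V_0$. Replace every pair of crossing segments $ww'$ and $zz'$ by paths
\[
w,\ x,\ p,\ x',\ w'\qquad\text{and}\qquad z,\ y,\ p,\ y',\ z'.
\]
Here $p$ is placed on the crossing and has sort $V^2$, the vertices $x,x'$ have sort $V_1$, and $y,y'$ have sort $V_2$. The result is a planar graph $K$. A map of $w,w',z,z'$ into $V_0$ extends to these paths, respecting sorts, precisely if it identifies $w$ with $w'$ and $z$ with $z'$. The extension is then unique. So there are exactly $\hom(F,G)$ sort-respecting homomorphisms from $K$ to $I(G)$. Hence $\hom(F,G)=\hom(F,H)$ for all $F$, and $G\cong H$.
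\end{proof}

No invertible-map equivalence is isomorphism~\cite{DGL}, and those with at least six variables over all primes are not implied by any $\Ck{\ell}$-equivalence, see~\cite{LPS}. So \cref{thm:dichotomy} contains the first two theorems of~\cite{LPS}, without the need for a lower bound construction over planar base graphs.

\section{Conclusion}

We showed that a constant number of bits per vertex makes every graph identifiable in three-variable counting logic. Hence there is no analogue of the CFI theorem for monadic second-order logic on graphs, and unary predicates suffice for FPC to express all polynomial-time graph properties. This does not give a logic for \textsc{Ptime}, because our colouring is not computed in an isomorphism-invariant way.

The number of colours is certainly far from optimal. We do not know whether a single unary predicate suffices when three is replaced by a larger constant. It is also open whether \cref{thm:main} extends to relations of higher arity, with constants depending on the arity. The difficulty is that quotients of sets of tuples then matter, and these have no points of their own to carry colours.

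Of the questions in~\cite{LPS}, the one on CMSO remains open only for fewer than $77$ variables. \Cref{thm:dichotomy} does not cover Lindström extensions that are restricted to one-dimensional interpretations. In particular, we leave open the question about the CSP quantifiers of Hella~\cite{Hella}.

\end{document}
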